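\documentclass[11pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Gradient inequalities for heat semigroups on Lie groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the heat semigroup of any left-invariant sub-Laplacian on a connected Lie group of polynomial growth satisfies $|\nabla P_tf|\le K\,P_t|\nabla f|$, with $K$ independent of $t$, together with an inequality of Li--Yau type. This covers all Carnot groups and settles the endpoint case left open by Driver and Melcher. Each of the two inequalities characterises polynomial growth among connected Lie groups.

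For small times, both inequalities hold on every connected Lie group and every compact sub-Riemannian manifold. They are deduced from sharp bounds on the logarithmic derivatives of the heat kernel, which rest on a concentration inequality for the increments of the Brownian bridge between distant points.

As applications, the heat kernel measures of a Lie group of polynomial growth satisfy the logarithmic Sobolev inequality, and can be coupled at bounded distance.
\end{abstract}

\section{Introduction}

A gradient inequality bounds the derivative of a solution of the heat equation, point by point, by quantities attached to the same time. Two such inequalities govern much of the analysis on complete Riemannian manifolds with non-negative Ricci curvature. The first, which comes from Bakry--\'Emery theory, is
\begin{equation}\label{eq:BE}
|\nabla P_tf|\le K\,P_t|\nabla f|,
\end{equation}
where $P_t$ is the heat semigroup. The second, due to Li and Yau \cite{LY}, states that $u=P_tf$ satisfies, for $f\ge0$,
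\begin{equation}\label{eq:LY}
|\nabla\log u|^2\le\alpha\,\partial_t\log u+\frac{\beta}{t}.
\end{equation}
In that setting one can take $K=\alpha=1$, and both proofs start from Bochner's formula.

This paper deals with sub-Laplacians $L=\sum X_i^2$, where $X_1,\dots,X_k$ are left-invariant vector fields generating the Lie algebra of a connected Lie group $G$. Here $P_t=e^{tL}$, and $\nabla f=(X_1f,\dots,X_kf)$ is the horizontal gradient. Bochner's formula no longer gives a lower curvature bound, and (\ref{eq:BE}) fails with $K=1$ on the Heisenberg group. The question is whether the two inequalities hold with worse constants. We first review what is known.

Driver and Melcher \cite{DM} proved on the Heisenberg group that $|\nabla P_tf|^q\le K_qP_t|\nabla f|^q$ for every $q>1$. Melcher \cite{Mel} extended this to all Lie groups, with a constant independent of $t$ in the nilpotent case; see also \cite{BB} for $\mathrm{SU}(2)$. Their method does not reach the endpoint $q=1$, which is the case that yields logarithmic Sobolev and isoperimetric inequalities. The endpoint was obtained by H.-Q.~Li \cite{Li} for the Heisenberg group, with other proofs in \cite{BBBC}. It was then proved for H-type groups by Eldredge \cite{Eld} and Hu--Li \cite{HL}, and for further groups of step two, including the free one on three generators, by Mao and Zhang \cite{MZ}. These works rely on explicit integral formulas for the heat kernel, which are special to step two. Similarly, inequalities of the form (\ref{eq:LY}) were proved under step-two hypotheses by Cao--Yau \cite{CY}, Bakry--Baudoin--Bonnefont--Qian \cite{BBBQ} and Baudoin--Garofalo \cite{BG}. We know of no earlier proof of (\ref{eq:BE}) or (\ref{eq:LY}) for a Carnot group of step three or more.

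On a general group of polynomial growth, one has Gaussian upper and lower bounds for the heat kernel $p_t$ and Gaussian upper bounds for its derivatives \cite{SC,VSC}. The constants in the exponentials do not match. Dividing one bound by another therefore loses a factor which is exponential in $d^2/t$, where $d$ is the Carnot--Carath\'eodory distance. One can absorb this loss by changing the time, as in the inequality $|\nabla P_tf|^2\le CP_{Ct}|\nabla f|^2$ of Coulhon, Jiang, Koskela and Sikora \cite{CJKS}. But semigroup interpolation requires the same time on both sides. We show that the loss can be removed altogether.

\subsection{Gradient inequalities on Lie groups}

Let $\cD$ be the space of smooth bounded functions with bounded horizontal gradient. Throughout the paper, (\ref{eq:BE}) is understood for all $f\in\cD$, and (\ref{eq:LY}) for all bounded measurable $f\ge0$ which are not zero almost everywhere. Our main result is the following.

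\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group with a left-invariant sub-Laplacian. The following are equivalent.
\begin{enumerate}
\item The group $G$ has polynomial growth.
\item There exists $K$ such that (\ref{eq:BE}) holds for all $t>0$.
\item There exist $\alpha,\beta>0$ such that (\ref{eq:LY}) holds for all $t>0$.
\end{enumerate}
\end{theorem}

Both inequalities come from the next estimates, in which $d=d(x,y)$.

\begin{theorem}\label{thm:log}
If $G$ has polynomial growth, there exist $c,C>0$ such that for all $t>0$ and $x,y\in G$,
\begin{gather}
|\nabla_x\log p_t(x,y)|\le C\left(\frac1{\sqrt t}+\frac dt\right),\label{eq:space}\\
c\,\frac{d^2}{t^2}-\frac Ct\le\partial_t\log p_t(x,y)\le C\left(\frac{d^2}{t^2}+\frac1t\right).\label{eq:time}
\end{gather}
\end{theorem}

The Euclidean heat kernel shows that these bounds have the right order. For elliptic operators, (\ref{eq:space}) goes back to Sheu \cite{Sheu} and Hamilton \cite{Ham}; see also \cite{ST,Hsu}. Neel and Sacchelli \cite{NS} bound logarithmic derivatives of sub-Riemannian heat kernels for small times, away from abnormal minimisers. No assumption on geodesics is made here.

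For small times, neither the growth condition nor the group structure is needed.

\begin{theorem}\label{thm:local}
Let $M$ be a connected Lie group with a left-invariant sub-Laplacian, or a closed connected manifold with a smooth positive measure and a H\"ormander family of vector fields. There exists $t_0>0$ such that (\ref{eq:BE}), (\ref{eq:LY}), (\ref{eq:space}) and (\ref{eq:time}) hold for $0<t\le t_0$. Consequently $|\nabla P_tf|\le K^{1+t/t_0}P_t|\nabla f|$ for all $t>0$.
\end{theorem}

\subsection{Concentration for bridges}

Our comparison of blocks of different durations is loosely inspired by the work of Brieussel, Tessera and Zheng \cite{BTZ}. They obtain subgaussian concentration for random walks on groups of polynomial growth in situations where heat kernel estimates are unavailable. They regard the walk as a product of blocks, compare a block of duration $2n$ with blocks of duration $n$, and keep only exponential moments or $L^p$-norms, with constants that do not deteriorate with the scale.

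We consider the Brownian bridge from $x$ to $y$. When $d^2/t$ is large, the conditioning has exponentially small probability, and the Gaussian bounds give no useful direct control of a short piece of the bridge. We cut the bridge into about $d^2/t$ blocks and prove that each of them is subgaussian at its own diffusive scale (Theorem~\ref{thm:bridge}).

The blocks of a bridge are not independent. We use the following observation: lengthening one block changes $p_t(x,y)$ by a factor which does not depend on the block. We may thus average over the blocks, and each one bears only its share of the loss in the Gaussian bounds. This share is bounded. The same observation shows that the logarithmic time derivatives of the blocks have equal covariances. This makes $\log p_t$ almost convex in $t$, and leads to the lower bound in (\ref{eq:time}).

A second idea of \cite{BTZ}, which has its origin in Thompson's work \cite{Tho}, is that diffusivity passes to extensions by almost ultrametric subgroups. We use it to prove that (\ref{eq:BE}) forces polynomial growth.

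\subsection{Application to functional inequalities}

The interest of (\ref{eq:BE}) lies largely in its known consequences \cite{BBBC,Kuw}. We state two of them.

\begin{corollary}\label{cor:LSI}
Let $G$ have polynomial growth, let $K$ be as in Theorem~\ref{thm:main}, and let $t>0$.
\begin{enumerate}
\item Every $f\in\cD$ with $\inf f>0$ satisfies the logarithmic Sobolev inequality
\[
P_t(f\log f)-P_tf\log P_tf\le K^2t\,P_t\left(\frac{|\nabla f|^2}{f}\right).
\]
\item The laws at time $t$ of the Brownian motions started at $x$ and at $y$ have a coupling $(Z,Z')$ such that $d(Z,Z')\le Kd(x,y)$ almost surely.
\end{enumerate}
\end{corollary}

\section{Review of Gaussian estimates}\label{sec:review}

Let $M$ be a connected manifold with a smooth positive measure $m$, and let $X_1,\dots,X_k$ be smooth vector fields satisfying H\"ormander's condition. We assume that the Carnot--Carath\'eodory distance $d$ is complete. It is then geodesic, and closed balls are compact. Write $V(x,r)=m(B(x,r))$.

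Set $L=-\sum X_i^*X_i$, with adjoints taken in $L^2(m)$. The semigroup $P_t=e^{tL}$ has a smooth, positive, symmetric kernel $p_t(x,y)$ with respect to $m$. We assume that $P_t1=1$, which is true on Lie groups and on closed manifolds. On a Lie group we take for $m$ a right Haar measure, so that $L=\sum X_i^2$.

\subsection{Regular spaces}

\begin{definition}\label{def:regular}
Let $A\ge1$ and $0<T\le\infty$. We call $M$ \emph{$A$-regular up to time $T$} if for all $x,y\in M$, $0<t<T$, $0<r<\sqrt T$ and all smooth $f$,
\begin{gather}
V(x,2r)\le A\,V(x,r),\tag{H1}\\
p_t(x,y)\ge\frac{1}{A\,V(x,\sqrt t)}\exp\left(-\frac{A\,d(x,y)^2}{t}\right),\tag{H2}\\
\left(p_t+\sqrt t\,|\nabla_xp_t|+t\,|\partial_tp_t|\right)(x,y)\le\frac{A}{V(x,\sqrt t)}\exp\left(-\frac{d(x,y)^2}{At}\right),\tag{H3}\\
\min_{b\in\mathbb R}\int_{B(x,r)}|f-b|\,dm\le Ar\int_{B(x,3r)}|\nabla f|\,dm.\tag{H4}
\end{gather}
\end{definition}

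The next proposition collects classical results.

\begin{proposition}\label{prop:examples}
The space $M$ is $A$-regular up to time $T$, for some $A$, in each of the following cases.
\begin{enumerate}
\item $M$ is a connected Lie group of polynomial growth and $T=\infty$.
\item $M$ is a connected Lie group and $T$ is finite.
\item $M$ is a closed manifold and $T$ is small enough.
\end{enumerate}
\end{proposition}

\begin{proof}
Doubling is due to Nagel, Stein and Wainger \cite{NSW} at small scales, and to Guivarc'h \cite{Gui73} at large scales in the first case.

In the first case, (H2) and (H3) are proved in \cite{SC} and \cite[Chapter VIII]{VSC}. In the second case, see \cite[Chapters V and IX]{VSC}, or the summary in \cite[Section 3]{BPV}. There the estimates are stated for $t<1$, and up to powers of the modular function. These powers are at most $e^{Cd}\le C_\varepsilon e^{\varepsilon d^2/t}$ for any $\varepsilon>0$, and multiplying the fields by $\sqrt T$ gives any finite $T$. In the third case, (H2) and (H3) are due to Jerison and S\'anchez-Calle \cite{JSC}, and (H4) to Jerison \cite{Jer}; see also \cite[Section 11]{HK}.

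On a Lie group, it suffices to check (H4) at the identity $e$. Integrating along a geodesic and using right invariance of $m$, we get for $d(e,g)<2r$
\[
\int_{B(e,r)}|f(y)-f(yg)|\,dm(y)\le2r\int_{B(e,3r)}|\nabla f|\,dm .
\]
Integrate over $g\in B(e,2r)$ and use (H1). This gives (H4), because the modular function is trivial in the first case and is bounded above and below on $B(e,\sqrt T)$ in the second.
\end{proof}

Sections \ref{sec:bridge} to \ref{sec:gradient} establish the following general statement.

\begin{theorem}\label{thm:general}
If $M$ is $A$-regular up to time $T$, then (\ref{eq:BE}), (\ref{eq:LY}), (\ref{eq:space}) and (\ref{eq:time}) hold for $0<t<cT$. The constant $c>0$ and the constants in the four inequalities depend only on $A$.
\end{theorem}

\begin{notation}
Until the end of the proof of Theorem~\ref{thm:general}, the space $M$ is $A$-regular up to time $T$. The letters $c,C$ denote positive constants depending only on $A$, whose values may change from line to line. We shall use (H1)--(H4) only at times bounded by a constant multiple of the time under consideration, which is always assumed to be less than $cT$. We set
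\[
a=\frac1{2A},\qquad\Lambda=\lceil2A^2\rceil\ge2 .
\]
The composition of two kernels is $(q\circ q')(x,y)=\int q(x,z)q'(z,y)\,dm(z)$. By convention, composing with $p_0$ has no effect.
\end{notation}

\subsection{Lengthening a single block}

In Sections \ref{sec:bridge} and \ref{sec:log}, the Gaussian bounds enter through the next lemma.

\begin{lemma}\label{lem:block}
At every pair $(x,y)$, with $d=d(x,y)$, we have
\begin{gather}
p_s+\sqrt s\,|\nabla_xp_s|+s\,|\partial_sp_s|\le Ce^{-ad^2/s}\,p_{\Lambda s},\label{eq:up}\\
p_{\Lambda s}\le A^2e^{Ad^2/s}\,p_s.\label{eq:down}
\end{gather}
\end{lemma}

\begin{proof}
As $A/\Lambda\le a$, conditions (H1) and (H2) give
\begin{equation}\label{eq:dom}
V(x,\sqrt s)^{-1}e^{-ad^2/s}\le Cp_{\Lambda s}(x,y).
\end{equation}
Since $1/A=2a$, combining this with (H3) gives (\ref{eq:up}). By (H3) again, $p_{\Lambda s}(x,y)\le A/V(x,\sqrt s)$, so (\ref{eq:down}) follows from (H2).
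\end{proof}

Integrating (\ref{eq:up}), we recover the usual subgaussian concentration of the displacement:
\begin{equation}\label{eq:free}
\int e^{ad(x,y)^2/s}\,p_s(x,y)\,dm(y)\le C.
\end{equation}

\begin{remark}\label{rk:dom}
Let $s/2\le\sigma\le2s$ and $d(x,x')\le\sqrt s$. Then $d(x',y)^2\ge\frac12d(x,y)^2-s$. By (H1), (H3) and (\ref{eq:dom}), each of $p_\sigma(x,y)$, $s|\partial_\sigma p_\sigma(x,y)|$ and $\sqrt s\,|\nabla_{x'}p_s(x',y)|$ is at most $Cp_{\Lambda s}(x,y)$. This domination justifies all the differentiations under the integral sign below. It also shows that $P_s$ maps bounded measurable functions into $\cD$.
\end{remark}

\section{Gaussian concentration for the blocks of a bridge}\label{sec:bridge}

Fix $x,y\in M$ and write $d=d(x,y)$. Kernels written without arguments are evaluated at $(x,y)$.

Let $N\ge1$ and $t=Ns$. The \emph{bridge with $N$ blocks of duration $s$} is the random sequence $Z_0=x,Z_1,\dots,Z_N=y$ such that $(Z_1,\dots,Z_{N-1})$ has density
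\[
\frac1{p_t(x,y)}\prod_{j=1}^Np_s(z_{j-1},z_j)
\]
with respect to $m^{\otimes(N-1)}$. The \emph{energy} of the $j$th block is $\eta_j=d(Z_{j-1},Z_j)^2/s$. The aim of this section is the following result.

\begin{theorem}\label{thm:bridge}
For every $N\ge1$ and every $1\le j\le N$,
\[
\E\exp(a\eta_j)\le C\exp\left(C\frac{d^2}{Nt}\right).
\]
In particular, if $N\ge d^2/t$, then $\Prob\left(d(Z_{j-1},Z_j)\ge\lambda\sqrt s\right)\le Ce^{-a\lambda^2}$ for all $\lambda>0$.
\end{theorem}

\subsection{The total energy}

The sum of the energies is controlled by lengthening all the blocks at once.

\begin{lemma}\label{lem:energy}
We have $\sum_j\eta_j\ge d^2/t$ almost surely, and $\sum_j\E\eta_j\le C(N+d^2/t)$.
\end{lemma}

\begin{proof}
The triangle and Cauchy--Schwarz inequalities give $d^2\le N\sum_jd(Z_{j-1},Z_j)^2=t\sum_j\eta_j$. For the second claim, apply (\ref{eq:up}) to each of the $N$ factors of the density, and then (\ref{eq:down}) at time $t$:
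\[
\E\exp\Big(a\sum_j\eta_j\Big)\le C^N\,\frac{p_{\Lambda s}\circ\dots\circ p_{\Lambda s}}{p_t}=C^N\,\frac{p_{\Lambda t}}{p_t}\le C^NA^2e^{Ad^2/t}.
\]
Jensen's inequality concludes the proof.
\end{proof}

\subsection{Sharing the cost between the blocks}

Let $\ell\ge1$, $0\le i\le N-\ell$ and $\sigma>0$. By the semigroup property,
\begin{equation}\label{eq:swap}
\E\,\frac{p_\sigma(Z_i,Z_{i+\ell})}{p_{\ell s}(Z_i,Z_{i+\ell})}=\frac{p_{is}\circ p_\sigma\circ p_{(N-i-\ell)s}}{p_t}=\frac{p_{t-\ell s+\sigma}}{p_t}.
\end{equation}
The right-hand side does not depend on $i$.

\begin{proposition}\label{prop:shift}
Let $N\ge1$ and $t'=t+(\Lambda-1)t/N$. Then
\[
c\exp\left(a\frac{d^2}{Nt}\right)\le\frac{p_{t'}(x,y)}{p_t(x,y)}\le C\exp\left(C\frac{d^2}{Nt}\right).
\]
\end{proposition}

\begin{proof}
Take $\ell=1$ and $\sigma=\Lambda s$ in (\ref{eq:swap}). By (\ref{eq:up}), we get
\begin{equation}\label{eq:eachblock}
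\frac{p_{t'}}{p_t}\ge c\,\E\exp(a\eta_j)\qquad\text{for every }1\le j\le N.
\end{equation}
By Lemma~\ref{lem:energy}, some $j$ satisfies $\E\eta_j\ge d^2/(Nt)$. The lower bound follows by Jensen's inequality.

For the upper bound, consider the bridge $(Z'_j)$ from $x$ to $y$ with $N'=N+\Lambda-1$ blocks of the same duration $s=t/N$. Its total duration is $t'$. Denote its energies by $\eta'_j$. For $0\le i\le N-1$, apply (\ref{eq:swap}) to this bridge with $\ell=\Lambda$ and $\sigma=s$. Together with (\ref{eq:down}) and Jensen's inequality, this gives
\begin{equation}\label{eq:shorten}
\frac{p_t}{p_{t'}}=\E\,\frac{p_s(Z'_i,Z'_{i+\Lambda})}{p_{\Lambda s}(Z'_i,Z'_{i+\Lambda})}\ge A^{-2}\exp\left(-A\,\E\frac{d(Z'_i,Z'_{i+\Lambda})^2}{s}\right).
\end{equation}
Now $d(Z'_i,Z'_{i+\Lambda})^2/s\le\Lambda(\eta'_{i+1}+\dots+\eta'_{i+\Lambda})$, and each block occurs for at most $\Lambda$ values of $i$. Using Lemma~\ref{lem:energy}, with $N'\le\Lambda N$ and $t'\ge t$, we obtain
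\[
\sum_{i=0}^{N-1}\E\frac{d(Z'_i,Z'_{i+\Lambda})^2}{s}\le\Lambda^2\sum_{j=1}^{N'}\E\eta'_j\le C\left(N+\frac{d^2}t\right).
\]
So one term of the left-hand sum is at most $C(1+d^2/(Nt))$. We use this value of $i$ in (\ref{eq:shorten}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bridge}]
Combine (\ref{eq:eachblock}) with the upper bound of Proposition~\ref{prop:shift}. The tail estimate is Markov's inequality.
\end{proof}

\section{Logarithmic derivatives of the heat kernel}\label{sec:log}

Given $x,y,t$, we choose in the next two subsections
\begin{equation}\label{eq:N}
N=2+\lfloor d^2/t\rfloor,\qquad s=t/N.
\end{equation}
Then $N\ge2$ and $d^2/t\le N\le2(1+d^2/t)$. Proposition~\ref{prop:shift} gives $p_{t'}\le Cp_t$ at the pair $(x,y)$.

\subsection{Upper bounds}

\begin{proposition}\label{prop:upper}
We have
\[
|\nabla_x\log p_t|\le C\left(\frac1{\sqrt t}+\frac dt\right)\qquad\text{and}\qquad|\partial_t\log p_t|\le C\left(\frac1t+\frac{d^2}{t^2}\right).
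\]
\end{proposition}

\begin{proof}
Write $p_t=p_s\circ p_{t-s}$, and let the derivative act on the first factor. By (\ref{eq:up}),
\[
\sqrt s\,|\nabla_xp_t|+s\,|\partial_tp_t|\le\left(\sqrt s\,|\nabla_xp_s|+s\,|\partial_sp_s|\right)\circ p_{t-s}\le C\,p_{\Lambda s}\circ p_{t-s}=Cp_{t'}\le Cp_t.
\]
It remains to note that $1/s\le2(1/t+d^2/t^2)$.
\end{proof}

\subsection{Almost convexity in time}

Proposition~\ref{prop:shift} shows that $\log p_t$ increases by the expected amount over suitable intervals of time. To obtain a pointwise bound we must exclude oscillations, which is the purpose of the next statement.

\begin{proposition}\label{prop:convex}
We have $\displaystyle\partial_t^2\log p_t\ge-C\left(\frac1{t^2}+\frac{d^2}{t^3}\right)$.
\end{proposition}

\begin{proof}
Consider the bridge with the parameters (\ref{eq:N}), and set
\[
\xi_j=(\partial_s\log p_s)(Z_{j-1},Z_j).
\]
Proposition~\ref{prop:upper}, applied at time $s$, gives $|\xi_j|\le C(1+\eta_j)/s$. Since $N\ge d^2/t$, Theorem~\ref{thm:bridge} yields
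\begin{equation}\label{eq:xi}
\E\xi_j^2\le C/s^2=CN^2/t^2 .
\end{equation}

Now differentiate the identity $p_{\sigma_1}\circ\dots\circ p_{\sigma_N}=p_{\sigma_1+\dots+\sigma_N}$ at $\sigma_1=\dots=\sigma_N=s$, first in $\sigma_i$ and then in $\sigma_j$ for some $j\ne i$. Remark~\ref{rk:dom} allows us to do so under the integral. Dividing by $p_t$, we get
\[
\E\xi_i=\frac{\partial_tp_t}{p_t},\qquad\E[\xi_i\xi_j]=\frac{\partial_t^2p_t}{p_t}.
\]
Hence $\mathrm{Cov}(\xi_i,\xi_j)=\partial_t^2\log p_t$ for all $i\ne j$. As for exchangeable variables, a common covariance cannot be very negative:
\[
0\le\mathrm{Var}\Big(\sum_j\xi_j\Big)\le\sum_j\E\xi_j^2+N(N-1)\,\partial_t^2\log p_t .
\]
By (\ref{eq:xi}) and $N\ge2$, we conclude that $\partial_t^2\log p_t\ge-CN/t^2$.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $\displaystyle\partial_t\log p_t\ge c\,\frac{d^2}{t^2}-\frac Ct$.
\end{proposition}

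\begin{proof}
Let $\varphi(\tau)=\log p_\tau(x,y)$, and let $C_1$ be the constant of Proposition~\ref{prop:convex}. Let $N_0\ge\Lambda$ be an integer, to be chosen in terms of $A$ only. Define $\tau$ and $h$ by
\[
t=\tau+h,\qquad h=(\Lambda-1)\tau/N_0.
\]
Then $t/2\le\tau\le t$ and $h/t=(\Lambda-1)/(N_0+\Lambda-1)$. The lower bound of Proposition~\ref{prop:shift}, at time $\tau$ and with $N_0$ blocks, gives
\[
\varphi(t)-\varphi(\tau)\ge\frac{ad^2}{N_0\tau}-C\ge\frac a\Lambda\,\frac{hd^2}{t^2}-C.
\]
On the other hand, Taylor's formula and Proposition~\ref{prop:convex} on $[\tau,t]$ give
\[
\varphi(\tau)\ge\varphi(t)-h\varphi'(t)-4C_1h^2\left(\frac1{t^2}+\frac{d^2}{t^3}\right).
\]
Adding the two inequalities and dividing by $h$, we get
\[
\varphi'(t)\ge\left(\frac a\Lambda-4C_1\frac ht\right)\frac{d^2}{t^2}-\frac Ch-\frac{4C_1h}{t^2}.
\]
Choose $N_0$ so that $4C_1h/t\le a/(2\Lambda)$. Then $h/t$ is a constant depending only on $A$, and the proposition follows.
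\end{proof}

This proves (\ref{eq:space}) and (\ref{eq:time}).

\subsection{The Li--Yau inequality}

\begin{proof}[Proof of (\ref{eq:LY})]
Square (\ref{eq:space}), and bound $d^2/t^2$ by means of Proposition~\ref{prop:lower}. We obtain $\alpha,\beta>0$, depending only on $A$, such that
\[
\frac{|\nabla_xp_t|^2}{p_t}\le\alpha\,\partial_tp_t+\frac\beta t\,p_t
\]
on $M\times M$. For $u=P_tf$ with $f\ge0$, the Cauchy--Schwarz inequality gives
\[
\frac{|\nabla u(x)|^2}{u(x)}\le\int\frac{|\nabla_xp_t(x,y)|^2}{p_t(x,y)}f(y)\,dm(y)\le\alpha\,\partial_tu(x)+\frac\beta t\,u(x).
\]
Dividing by $u(x)$ gives (\ref{eq:LY}).
\end{proof}

\section{The gradient inequality}\label{sec:gradient}

We deduce (\ref{eq:BE}) from a weighted $L^1$ Poincar\'e inequality for the heat kernel measure. This reduction is the one used in step two \cite{BBBC,Eld}, and the weighted inequality is a $U$-bound in the sense of Hebisch and Zegarli\'nski \cite{HZ}. In those papers it comes from precise asymptotics of the kernel. Here it comes from the lower bound in (\ref{eq:time}), through an integration by parts in the style of the Lyapunov function method \cite{BBCG}.

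\subsection{A weighted Poincar\'e inequality}

Fix $o\in M$ and $t$, and write
\[
p=p_t(o,\cdot),\qquad w=1+d(o,\cdot)/\sqrt t.
\]
All integrals are with respect to $m$.

\begin{proposition}\label{prop:weighted}
For every $f\in\cD$ there exists $b\in\mathbb R$ such that
\[
\int|f-b|\,w\,p\le C\sqrt t\int|\nabla f|\,p .
\]
\end{proposition}

\begin{proof}
The kernel is symmetric and $Lp=\partial_tp_t(o,\cdot)$. Thus (\ref{eq:space}) and (\ref{eq:time}) give
\begin{equation}\label{eq:lyap}
\sqrt t\,|\nabla p|\le Cwp,\qquad t\,Lp\ge(cw^2-C)\,p .
\end{equation}
Let $b\in\mathbb R$ and $g=|f-b|$. Recall that a function which is $\kappa$-Lipschitz for $d$ has a distributional horizontal gradient of norm at most $\kappa$ almost everywhere \cite{GN}. In particular $|\nabla w|\le1/\sqrt t$. We also have $|\nabla g|\le|\nabla f|$ almost everywhere.

The function $g/w$ is bounded and Lipschitz, while $Lp$ and $\nabla p$ are integrable by (\ref{eq:up}). Using the cut-offs $\min\{1,(2-d(o,\cdot)/n)_+\}$ and letting $n\to\infty$, we may therefore integrate by parts:
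\[
t\int\frac gw\,Lp=-t\int\nabla\Big(\frac gw\Big)\cdot\nabla p\le C\sqrt t\int\left(\frac{|\nabla f|}w+\frac g{\sqrt t\,w^2}\right)wp .
\]
Inserting the second inequality of (\ref{eq:lyap}) in the left-hand side, we get
\[
\int gwp\le C_2\sqrt t\int|\nabla f|\,p+C_2\int\frac gw\,p ,
\]
where $C_2$ depends only on $A$. All these integrals are finite by (\ref{eq:free}).

Let $R=\sqrt{2C_2}$ and $B=B(o,R\sqrt t)$. Outside $B$ we have $C_2/w\le w/2$, so that part of the last integral is absorbed by the left-hand side. It follows that
\begin{equation}\label{eq:Ubound}
\int gwp\le2C_2\sqrt t\int|\nabla f|\,p+2C_2\int_Bg\,p .
\end{equation}
Now choose $b$ realising the minimum in (H4) for the ball $B$. By (H2) and (H3), we have $c\le V(o,\sqrt t)\,p\le C$ on $B(o,3R\sqrt t)$. Hence
\[
\int_Bg\,p\le\frac{C\sqrt t}{V(o,\sqrt t)}\int_{B(o,3R\sqrt t)}|\nabla f|\le C\sqrt t\int|\nabla f|\,p .
\]
Together with (\ref{eq:Ubound}), this proves the proposition.
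\end{proof}

\subsection{Proof of the gradient inequality}

\begin{proof}[End of the proof of Theorem~\ref{thm:general}]
Only (\ref{eq:BE}) remains. Let $f\in\cD$ and $o\in M$, and take $b$ from Proposition~\ref{prop:weighted}. Since $P_t1=1$, we have $\nabla P_tf=\nabla P_t(f-b)$. By (\ref{eq:space}),
\[
|\nabla P_tf|(o)\le\int|\nabla_xp_t(o,\cdot)|\,|f-b|\le\frac C{\sqrt t}\int|f-b|\,wp\le C\,P_t|\nabla f|(o).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:log} and~\ref{thm:local}, and of $1\Rightarrow2,3$ in Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} in the three cases of Proposition~\ref{prop:examples}. The last assertion of Theorem~\ref{thm:local} follows by iterating (\ref{eq:BE}) $\lceil t/t_0\rceil$ times, with $K\ge1$. This is legitimate because the semigroup preserves $\cD$.
\end{proof}

\subsection{Logarithmic Sobolev inequalities}

The next lemma is the standard Bakry--\'Emery interpolation, as in \cite{BBBC}. We recall its proof because we need both halves.

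\begin{lemma}\label{lem:entropy}
Let $G$ be a connected Lie group on which (\ref{eq:BE}) holds for all $t>0$. Then every $f\in\cD$ with $\inf f>0$ satisfies
\[
\frac t{K^2}\,\frac{|\nabla P_tf|^2}{P_tf}\le P_t(f\log f)-P_tf\log P_tf\le K^2t\,P_t\left(\frac{|\nabla f|^2}f\right).
\]
If moreover $f\le1$, then
\begin{equation}\label{eq:hamilton}
t\,|\nabla\log P_tf|^2\le K^2\log(1/P_tf).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_s=P_{t-s}f$. These functions are uniformly bounded above and away from zero, and their gradients are uniformly bounded. As $(\partial_s+L)(u_s\log u_s)=|\nabla u_s|^2/u_s$, It\^o's formula gives
\[
P_t(f\log f)-P_tf\log P_tf=\int_0^tP_s\left(\frac{|\nabla u_s|^2}{u_s}\right)ds .
\]
By (\ref{eq:BE}) and the Cauchy--Schwarz inequality,
\[
|\nabla u_s|^2\le K^2u_s\,P_{t-s}\left(\frac{|\nabla f|^2}f\right),\qquad|\nabla P_tf|^2=|\nabla P_su_s|^2\le K^2P_tf\;P_s\left(\frac{|\nabla u_s|^2}{u_s}\right).
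\]
This gives the two bounds. If $f\le1$, then $f\log f\le0$, whence (\ref{eq:hamilton}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LSI}]
The first point is contained in Lemma~\ref{lem:entropy}. For the second, we use Kuwada's duality theorem \cite[Theorem 2.2 and Section 4]{Kuw}. For a sub-Laplacian on a Lie group, it states that (\ref{eq:BE}) implies that $P_t$ is $K$-Lipschitz on probability measures for the $L^\infty$-Wasserstein distance. Apply this to $\delta_x$ and $\delta_y$.
\end{proof}

\section{Necessity of polynomial growth}\label{sec:converse}

In this section $G$ is an arbitrary connected Lie group, and constants may depend on $G$ and $L$. We write $|g|=d(e,g)$ and $V(r)=V(e,r)$. Let $(W_t)$ be the Brownian motion generated by $L$ and started at $e$. Recall that $d$ is left-invariant and quasi-isometric to the word metrics of $G$, and that $G$ is regular up to any finite time.

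\subsection{Extensions by almost ultrametric subgroups}

Following \cite{BTZ}, we call a closed subgroup $E$ of $G$ \emph{almost ultrametric} if for some $C$ and all $h_1,\dots,h_n\in E$,
\[
|h_1\cdots h_n|\le C\left(1+\log n+\max_i|h_i|\right).
\]
Every amenable connected Lie group has a closed normal almost ultrametric subgroup $E$ such that $G/E$ has polynomial growth. This comes from the theory of the exponential radical, due to Guivarc'h \cite[Proposition 5]{Gui80} and Osin \cite{Osin}; see also \cite{Cor} and \cite[Section 1.3]{BTZ}.

The next proposition is the Brownian version of a result proved in \cite{BTZ} for compactly supported steps, and we follow their argument.

\begin{proposition}\label{prop:diffusive}
If $G$ is amenable, there exists $R$ such that $\Prob(|W_n|<R\sqrt n)\ge1/2$ for all large integers $n$.
\end{proposition}

\begin{proof}
Let $E$ be as above and let $\pi:G\to G/E$ be the quotient map. Equip $G/E$ with the images of the fields $X_i$, so that $\pi(W_t)$ is its Brownian motion. Set
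\[
S_n=\max_{j\le n}|\pi(W_j)|,\qquad J_n=\max_{1\le j\le n}|W_{j-1}^{-1}W_j| .
\]
Horizontal paths lift from $G/E$ to $G$. So for $j\le n$ there exists $v_j\in G$ with $\pi(v_j)=\pi(W_j)$ and $|v_j|\le S_n$, and we take $v_0=e$. The elements $h_j=v_{j-1}W_{j-1}^{-1}W_jv_j^{-1}$ lie in $E$. They satisfy $|h_j|\le2S_n+J_n$ and $W_n=h_1\cdots h_nv_n$. Therefore
\begin{equation}\label{eq:AU}
|W_n|\le C(1+\log n+S_n+J_n).
\end{equation}

By (\ref{eq:free}) on $G$ at time $1$, we have $\Prob(J_n>\sqrt n)\le Cne^{-cn}$, which tends to zero. Since $G/E$ has polynomial growth, (\ref{eq:free}) holds on $G/E$ at all times. Choose $\lambda$ such that $\Prob(|\pi(W_j)|>\lambda\sqrt n)\le1/5$ for all $j\le n$ and all $n$. Applying the Markov property at the first $j$ with $|\pi(W_j)|>2\lambda\sqrt n$, we get
\[
\tfrac45\,\Prob(S_n>2\lambda\sqrt n)\le\Prob(|\pi(W_n)|>\lambda\sqrt n)\le\tfrac15 .
\]
Thus $S_n\le2\lambda\sqrt n$ with probability at least $3/4$, and we conclude by (\ref{eq:AU}).
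\end{proof}

\subsection{End of the proof of the main theorem}

\begin{proof}[Proof of $2\Rightarrow1$ in Theorem~\ref{thm:main}]
We first show that $G$ is amenable. Let $f$ be bounded and measurable, with $P_1f=f$. Then $f\in\cD$ by Remark~\ref{rk:dom}, and after an affine change we may assume $1/2\le f\le1$. By (\ref{eq:hamilton}), we have $n|\nabla\log f|^2\le K^2\log2$ for every integer $n\ge1$, so $f$ is constant. A locally compact group which carries an absolutely continuous probability measure without non-constant bounded harmonic functions is amenable \cite{Aze,Fur}. So Proposition~\ref{prop:diffusive} applies.

Let $n$ be large and $r=R\sqrt n$. Choose $\psi\in C_c^\infty(G)$ with $1_{B(e,r)}\le\psi\le1_{B(e,2r)}$, so that $P_n\psi(e)\ge1/2$. For $0<\varepsilon<1/2$, apply (\ref{eq:hamilton}) to $f=\varepsilon+(1-2\varepsilon)\psi$. It shows that $\sqrt{\log(1/P_nf)}$ is Lipschitz with constant $K/(2\sqrt n)$. Letting $\varepsilon\to0$, we obtain
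\[
P_n\psi\ge c_0:=\exp\left(-\big(\sqrt{\log2}+2KR\big)^2\right)\qquad\text{on }B(e,4r).
\]
As $P_n$ preserves $m$, it follows that
\[
c_0V(4r)\le\int P_n\psi\,dm=\int\psi\,dm\le V(2r).
\]
Taking $n=4^j$ gives $V(2^{j+2}R)\le V(2^{j+1}R)/c_0$ for all large $j$. Hence $G$ has polynomial growth.
\end{proof}

\begin{proof}[Proof of $3\Rightarrow1$ in Theorem~\ref{thm:main}]
This is the classical argument of Li and Yau. The function $f=p_1(e,\cdot)$ is bounded by (H3), so (\ref{eq:LY}) applies to $u(t,\cdot)=p_{t+1}(e,\cdot)$. In particular $\partial_t\log u\ge-\beta/(\alpha t)$, and thus $u(t,e)\ge ct^{-\beta/\alpha}$ for $t\ge1$.

Let $|y|\le\sqrt t$, and let $\gamma:[t,2t]\to G$ be a geodesic from $e$ to $y$ with constant speed $|y|/t$. By (\ref{eq:LY}),
\[
\frac d{d\tau}\log u(\tau,\gamma(\tau))\ge\frac{|\nabla\log u|^2}\alpha-\frac\beta{\alpha\tau}-\frac{|y|}t|\nabla\log u|\ge-\frac\beta{\alpha\tau}-\frac\alpha{4t}.
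\]
Hence $u(2t,y)\ge c\,u(t,e)\ge ct^{-\beta/\alpha}$ on $B(e,\sqrt t)$. Since $u(2t,\cdot)$ has integral $1$, we conclude that $V(\sqrt t)\le Ct^{\beta/\alpha}$ for $t\ge1$.
\end{proof}

\end{document}
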